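\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Lk}{{\rm Lk}}
\newcommand{\ee}{{\rm e}}

\begin{document}

\title{Random 2-complexes are virtually free-by-cyclic\\ up to the homology threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the sharp threshold at which the fundamental group of a Linial--Meshulam random
2-complex $Y$ stops being virtually free-by-cyclic. It is $p=c_2/n$, where
$c_2=2.7538\ldots$ is the constant at which giant 2-cycles appear. Below this threshold
$\pi_1(Y)$ is also coherent and locally indicable, a.a.s. We prove further that $\pi_1(Y)$
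is virtually special, and hence linear over $\Z$ and residually finite, in the larger range
$p\le 2.82/n$. The main tool is a new criterion for virtual specialness, in which the faces
around each edge are divided into two classes and every triangle is replaced by a cube.
\end{abstract}

\section{Introduction}

The random 2-complex $Y\in G(\Delta_n^{(2)},p)$ of Linial and Meshulam \cite{LM} has $n$
vertices and all $\binom n2$ edges, and contains each triangle independently with
probability $p$. Its fundamental group is one of the basic models of a random group.
Babson, Hoffman and Kahle \cite{BHK} proved that this group is hyperbolic and nontrivial
for $p\ll n^{-1/2-\epsilon}$, a.a.s.\footnote{That is, with probability tending to one as
$n\to\infty$.} Hoffman, Kahle and Paquette \cite{HKP} showed that it acquires property (T)
at $p=2\log n/n$.

Costa, Farber and Kappeler \cite{CFK} showed that the topology of $Y$ changes already when
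$p$ is of order $1/n$. For $p\ll n^{-1}$ the complex collapses to a graph, so that
$\pi_1(Y)$ is free. For $p=c/n$ they used the sign of the Euler characteristic to find a
nonabelian free subgroup when $c<3$ and nonzero second homology when $c>3$.

It is now known that there are two phase transitions at this scale. Apart from a few
tetrahedra, $Y$ collapses to a graph for $c<\gamma_2=2.455\ldots$ and does not for
$c>\gamma_2$, see \cite{ALLM,AL2}. The first 2-cycles which are not combinations of
tetrahedra appear later \cite{AL1,LP}, at
$$c_2=\frac{-\ln t}{(1-t)^2}=2.7538\ldots,\qquad\mbox{where}\quad
3(1-t)+(1+2t)\ln t=0,\quad 0<t<1.$$
Newman \cite{N} proved that $\pi_1(Y)$ is free for $c<\gamma_2$ and is not free for
$c>c_2$. These results do not describe the group between the two constants, and they do not
say what happens to it at $c_2$.

Our main theorem addresses both questions. A group is \emph{free-by-cyclic} if it has a
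free normal subgroup, possibly of infinite rank, with cyclic quotient. A group has a
property \emph{virtually} if some subgroup of finite index has it.

\begin{theorem}\label{main}
Let $Y\in G(\Delta_n^{(2)},p)$ and let $c$ be a constant.
\begin{enumerate}
\item[(A)] If $c<c_2$ and $p\le c/n$, then $\pi_1(Y)$ is virtually free-by-cyclic and
locally indicable, a.a.s.
\item[(B)] If $c>c_2$ and $c/n\le p\ll n^{-46/47}$, then $\pi_1(Y)$ is not virtually
free-by-cyclic, a.a.s.
\end{enumerate}
\end{theorem}

For larger $p$ the group has property (T), so it can be virtually free-by-cyclic only by
being finite. The principal step towards (A) is the following theorem, whose range extends
past $c_2$. By \emph{virtually special} we mean virtually the fundamental group of a
compact special cube complex in the sense of Haglund and Wise \cite{HW}.

\begin{theorem}\label{special}
If $p\le 2.82/n$, then $\pi_1(Y)$ is hyperbolic and virtually special, a.a.s.
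\end{theorem}

Virtually special groups are linear over $\Z$ by \cite{HW}, and free-by-cyclic groups are
coherent by a theorem of Feighn and Handel \cite{FH}. We obtain:

\begin{corollary}
If $p\le 2.82/n$, then a.a.s.\ $\pi_1(Y)$ embeds in some $GL_N(\Z)$ and is residually
finite. If $p\le c/n$ with $c<c_2$, then a.a.s.\ every finitely generated subgroup of
$\pi_1(Y)$ is finitely presented.
\end{corollary}

The closest earlier results concern other models of random groups. Ollivier and Wise
\cite{OW} cubulated Gromov's random groups at density below $1/6$. Kielak, Kropholler and
Wilkes \cite{KKW} showed that few-relator random groups of positive deficiency are
virtually free-by-cyclic, a.a.s.\ when the deficiency is at least two. In those models the
relators are long. Here all relators are triangles, and a number of vertex links
proportional to $n$ contain very short cycles.

To prove Theorem \ref{special} we divide the faces around every edge into two classes at
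random. This cuts each vertex link into small pieces. After coning off the exceptional
places, we construct a CAT(0) cube complex on which $\pi_1(Y)$ acts with free quasiconvex
stabilizers. We then apply a theorem of Groves and Manning \cite{GM}, which builds on the
work of Agol \cite{Ag} and Wise \cite{W2}. The resulting criterion, Theorem
\ref{criterion}, is deterministic; link conditions for cubulation of a different kind were
given by Ashcroft \cite{As}.

To prove Theorem \ref{main} we apply the Euler characteristic, as in \cite{CFK}, but to all
complexes immersed in $Y$ at once. This follows Wise's theory of nonpositive immersions
\cite{W1} (see also \cite{LW}) and yields local indicability. Theorems of Jaikin-Zapirain
and L\'opez-\'Alvarez \cite{JL} and of Kielak and Linton \cite{KL} then finish the proof.

\vskip 0.3cm
\noindent{\bf Basic Definitions}
\vskip 0.2cm

We write $v(Z)$, $e(Z)$, $f(Z)$ for the numbers of vertices, edges and faces (2-simplexes)
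of a finite simplicial 2-complex $Z$. The complex is \emph{pure} if it is the union of its
faces, and we identify a set of faces with the pure complex which it spans. A pure complex
is \emph{closed} if each of its edges lies in at least two faces. A \emph{tetrahedron} is
the boundary of a 3-simplex.

The \emph{incidence graph} of a pure complex $Z$ joins each face to its three edges. If it
is connected, $Z$ is \emph{strongly connected}. In this case the first Betti number of the
incidence graph is
\begin{equation}\label{rank}
r(Z)=2f(Z)-e(Z)+1=\chi(Z)+f(Z)-v(Z)+1.
\end{equation}

The \emph{link} $\Lk(x)$ is the graph whose vertices are the edges at $x$ (equivalently,
the neighbours of $x$) and whose edges are the faces at $x$. A \emph{fan} with centre $x$
is a sequence of faces forming a simple path in $\Lk(x)$. A \emph{wheel} with centre $x$ is
a set of faces forming a cycle in $\Lk(x)$; its edges at $x$ are its \emph{spokes}. Cycles
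in graphs have no repeated vertices.

A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups
maps onto $\Z$.

\section{Small subcomplexes and straight fans}

A strongly connected complex can be built from one face by attaching the others one at a
time, each along at least one edge which is already present. Call such a step
\emph{exceptional} if it adds no vertex. The number of exceptional steps is $f-v+2$. A step
in which exactly $i$ edges of the new face are already present increases $r$ by $i-1$.

\begin{lemma}\label{small}
Let $Z$ be strongly connected with $f(Z)\le v(Z)$.
\begin{enumerate}
\item[(a)] One has $r(Z)\le 3$, and if $r(Z)\ge2$ then $Z$ is simply connected.
\item[(b)] If $H_2(Z;\Q)=0$, then at most two vertices are centres of wheels in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) There are at most two exceptional steps. The other steps change neither $r$ nor the
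homotopy type, and a step with $i=2$ also preserves the homotopy type. In a complex built
without exceptional steps every cycle of length three bounds a face. Hence the first
exceptional step has $i\le2$, and $r(Z)\le 3$.

If $r(Z)\ge2$, there are two exceptional steps, and their values of $i$ are $(2,2)$,
$(2,3)$ or $(1,3)$. In the first two cases the complex is contractible before the second
exceptional step, so $Z$ is simply connected. In the last case, the complex before the
second exceptional step is obtained by identifying two vertices of a complex $T$ built
without exceptional steps. It is homotopy equivalent to a circle. The boundary of the next
face lifts to a path of length three in $T$. This path is not closed, since the face is new.
It therefore joins the two identified vertices, and the new face kills the fundamental
group.

(b) We have $\chi(Z)\le1$, so $r(Z)\le2$ by (\ref{rank}). A wheel defines a cycle in the
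incidence graph, which passes through its faces and spokes. Among three wheels with distinct
centres, each has a spoke which avoids the other two centres. The three cycles would
therefore be linearly independent, which is impossible.
\end{proof}

\begin{definition}
A \emph{splitting} of a 2-complex divides the faces containing each edge into two classes,
which may be empty. A fan is \emph{straight} if any two consecutive faces of it lie in the
same class at their common edge. In particular a single face is a straight fan.
\end{definition}

\begin{lemma}\label{fans}
Let $p\le 2.82/n$ and let $M$ be a constant. Then a.a.s.\ $Y$ has a splitting such that
every strongly connected union $Z$ of at most $M$ straight fans satisfies $f(Z)\le v(Z)$.
In particular this inequality holds for every strongly connected subcomplex with at most
$M$ faces.
\end{lemma}

\begin{proof}
Put $c=2.82$. Independently at each edge, choose uniformly a division into two classes
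whose sizes differ by at most one. If the edge lies in $k\ge 2$ faces, two given faces fall
in the same class with probability
$$s_k=\frac{k-2}{2(k-1)}\quad(k\mbox{ even}),\qquad s_k=\frac{k-1}{2k}\quad(k\mbox{ odd}).$$
This sequence is nondecreasing. The number $js_{j+1}$ equals $(j-1)/2$ for odd $j$, and
$(j-1)/2+1/(2j+2)$ for even $j$. So for a Poisson variable $N$ of mean $c$,
\begin{equation}\label{sub}
c\,\E s_{N+2}=\sum_{j\ge1}\frac{\ee^{-c}c^j}{j!}\,js_{j+1}
=\frac{c-1}2+\frac{1-\ee^{-2c}}{4c}<0.91+\frac1{11.28}<1 .
\end{equation}
Fix $q$ with $\E s_{N+2}<q<1/c$.

Let $Z\subset\Delta_n^{(2)}$ be a pure complex with $v\le\log^3n$ vertices, and mark $t$
edges, each lying in exactly two faces of $Z$. Consider the event that $Z\subset Y$ and
that at every marked edge these two faces are in the same class. We claim that for large
$n$ its probability is at most
\begin{equation}\label{prob}
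2p^{f(Z)}q^t .
\end{equation}
Condition on $Z\subset Y$ and on the set of all other faces of $Y$ spanned by vertices of
$Z$. Let $J$ be the size of this set. At least $t-3J$ marked edges lie in none of these $J$
faces. The numbers of faces at those edges are independent and distributed as
$2+{\rm Bin}(n-v,p)$. The conditional probability is therefore at most $q^{t-3J}$. Since
$\E q^{-3J}\le\exp(v^3pq^{-3})\le2$, the claim follows.

By (\ref{prob}), the expected number of straight fans with $\ell$ faces is at most
$2n^{\ell+2}p^\ell q^{\ell-1}=O(n^2(cq)^\ell)$. Hence a.a.s.\ all straight fans have at
most $\log^2n$ faces. Assume this, and suppose that $Z$ is a strongly connected union of at
most $M$ straight fans with $f(Z)>v(Z)$.

Order these fans so that each shares an edge with an earlier one. Run through each fan in
both directions, starting from a face containing such an edge. This lists the faces of $Z$
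in at most $2M$ runs, each a straight fan. Delete repeated faces and stop after the third
exceptional step. We obtain a strongly connected complex $Z_0$ with $f=v+1$ and $r\le6$.

If a retained face is followed in its run by a deleted one, then either it is the first
face of the run, or it is attached along at least two edges and so is exceptional. Thus the
faces of $Z_0$ are partitioned into at most $4M+3$ straight fans, which we call pieces. The
isomorphism type of $Z_0$ with its pieces is determined by the lengths of the pieces, the
way each piece starts, and the positions and third vertices of the three exceptional steps.
There are $(\log n)^{O(1)}$ possibilities.

There are at least $f-4M-3$ pairs of consecutive faces in the pieces. If $d$ of these pairs
meet along the same edge, that edge lies in at least $2d$ faces of $Z_0$. On the other hand,
writing $\deg$ for the number of faces of $Z_0$ at an edge,
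$$\sum(\deg-1)=3f-e=f-1+r\le f+5.$$
It follows that all but $O(1)$ of the pairs meet along edges lying in exactly two faces of
$Z_0$. We mark these edges. By (\ref{prob}), the expected number of such complexes $Z_0$ in
$Y$ is at most
$$(\log n)^{O(1)}\max_f\, n^{f-1}p^fq^{f-O(1)}\le\frac{(\log n)^{O(1)}}{n},$$
which tends to zero.
\end{proof}

\section{Cone complexes and cube complexes}

This section is deterministic. A \emph{cone complex} $\hat Y$ is obtained from a finite
connected simple graph, its \emph{base}, by attaching cones over finitely many connected
subgraphs. We assume that the base and these subgraphs each have an edge. Such complexes
are familiar from graphical small cancellation theory.

The link of a base vertex $x$ is a bipartite graph. It has an \emph{edge node} for each
base edge at $x$ and a \emph{cone node} for each cone containing $x$, and adjacency is given
by inclusion. A \emph{splitting} of $\hat Y$ divides the cones containing each base edge
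into two classes. A walk in a link has a \emph{break} whenever it passes through an edge
node between two cones which are in different classes at that edge.

\begin{theorem}\label{criterion}
Suppose that a cone complex $\hat Y$ has a splitting for which every cycle in the link of
every base vertex has at least eight breaks. Then $G=\pi_1(\hat Y)$ is hyperbolic and
virtually special.
\end{theorem}

We use the theorem of Groves and Manning \cite[Theorem D]{GM}: {\it if a hyperbolic group
acts cocompactly on a CAT(0) cube complex, and all cell stabilizers are quasiconvex and
virtually special, then the group is virtually special.} For the standard facts about
nonpositive curvature see \cite[Chapters II.4 and II.5]{BH}.

\begin{proof}
\emph{Step 1: a negatively curved metric.}
Make every triangle of every cone a hyperbolic triangle with angle $2\pi/3$ at the apex and
angles $\pi/7$ at the base. A cycle in the link of an apex has at least $3$ edges. A cycle
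in the link of a base vertex has more than $14$ edges. Thus all cycles in links have length
at least $2\pi$, and the universal cover $X$ of $\hat Y$ is CAT($-1$). Hence $G$ is
hyperbolic and torsion-free.

\medskip\noindent\emph{Step 2: sheets.}
Take one copy of each cone and two copies of each closed base edge, one for each class.
Glue each cone to the appropriate copy of each of its base edges. Call the resulting finite
complex $P$. It has a natural map to $\hat Y$.

Let $x$ be a base vertex of $\hat Y$. Split each edge node of its link in two according to
the classes, and call the components of the resulting graph \emph{clusters}. The vertices
of $P$ over $x$ correspond to the clusters, and the clusters are their links. A
non-backtracking walk in a cluster maps to a non-backtracking walk without breaks in the
link of $x$. This image cannot visit a node twice, since the first repetition would give a
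cycle with at most one break. So every cluster is a tree and embeds in the link of $x$.

A geodesic of length less than $\pi$ in the link of $x$, with both ends in a cluster, stays
in that cluster. Otherwise there is a path with at most six edges which meets the cluster
exactly in its two endpoints. These are edge nodes, because a cluster contains all link
edges at each of its cone nodes. Closing the path inside the cluster gives a cycle with at
most four breaks, a contradiction. The same convexity is clear at all other points of $P$.
Hence $P\to\hat Y$ is a local isometry.

We call the components of the pullback of $P$ to $X$ \emph{sheets}. By
\cite[II.4.14]{BH}, each sheet is the universal cover of a component of $P$, and it embeds
in $X$ as a convex subcomplex. Its stabilizer is isomorphic to the fundamental group of that
component and is quasiconvex in $G$.

These stabilizers are free. To see this, join each cone to each of its edges by a strip,
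instead of gluing them directly. The space obtained is a graph of contractible spaces, so
it is homotopy equivalent to a graph. Collapsing the strips maps it onto $P$, and the fibres
are points, stars and clusters. All fibres are trees, so this map of compact polyhedra is a
homotopy equivalence.

Every base edge of $X$ lies in exactly two sheets. For a base vertex $x$ of $X$, let $T_x$
be the graph whose vertices are the sheets through $x$, with one edge for each base edge at
$x$, joining the two sheets which contain it. The sheets through $x$ correspond to the
clusters. Given a cycle of length $k$ in $T_x$, join its consecutive edges by paths in the
clusters. We get a closed non-backtracking walk with $k$ breaks in the link of $x$. It
contains a cycle with at most $k+1$ breaks. Therefore
\begin{equation}\label{girth}
T_x \mbox{ has no cycles of length less than } 7.
\end{equation}

\medskip\noindent\emph{Step 3: the cube complex.}
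For a sheet $S$, let $F_S$ be the flag complex whose 1-skeleton consists of the base
vertices and base edges of $S$. Let $C_S$ be the cubical cone over $F_S$. Its vertices are
the pairs $(S,Q)$, where $Q$ is a simplex of $F_S$ or is empty, and its cubes are the
intervals $[Q',Q]_S$ with $Q'\subset Q$. The link of $(S,Q)$ in $C_S$ is the closed star of
$Q$ in $F_S$, which is a flag complex.

Form a cube complex $C$ from the disjoint union of the $C_S$ as follows. For each base
vertex $x$, identify all the vertices $(S,\{x\})$ and call the result $x$. For each base
edge $xy$, lying in sheets $S$ and $S'$, identify the squares $[\emptyset,\{x,y\}]_S$ and
$[\emptyset,\{x,y\}]_{S'}$ by the reflection which fixes $x$ and $y$. Thus
$$(S,\emptyset)=(S',\{x,y\}),\qquad (S',\emptyset)=(S,\{x,y\}).$$
We denote the vertex $(S,\emptyset)$ of $C$ by $S$.

The complex $C$ is simply connected. Let $C_0$ be the union of the identified squares.
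Cutting each of them along the diagonal $xy$ shows that $C_0$ is the base graph of $X$ with
a cone attached over the base graph of every sheet. Every cone of $X$ lies in a sheet and
$X$ is simply connected, so $C_0$ is simply connected. We recover $C$ from $C_0$ by adding
the cubes $[\emptyset,Q]_S$ with $|Q|\ge3$ in order of dimension. Each is attached along
the union of its facets containing $(S,\emptyset)$, which does not change the homotopy type.

Next we check that the links in $C$ are flag simplicial complexes. There are three kinds of
vertices.

(i) At $(S,Q)$ with $|Q|\ge3$ nothing has been identified, and the link is the same as in
$C_S$.

(ii) The link of $S$ is obtained from $F_S$ by attaching, along each edge $xy$, a separate
copy of the closed star of $xy$ in $F_{S'}$, where $S'$ is the other sheet containing $xy$.
Gluing flag complexes along a simplex gives a flag complex.

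(iii) The link of $x$ has the same vertex set as $T_x$. Each sheet $S$ through $x$
contributes a copy $\Sigma_S$ of the closed star of $x$ in $F_S$. This is a flag complex,
and a cone with apex $S$, on the set $N[S]$ consisting of $S$ and its neighbours in $T_x$.
For adjacent $S$ and $S'$, the complexes $\Sigma_S$ and $\Sigma_{S'}$ are glued along the
edge $SS'$. By (\ref{girth}), two different sets $N[S]$ and $N[S']$ have at most one common
element, unless $S$ and $S'$ are adjacent, in which case their intersection is $\{S,S'\}$.
So the link is simplicial and each $\Sigma_S$ is a full subcomplex of it.

Now take three or more pairwise adjacent vertices of this link. Their distances in $T_x$ are
at most two. By (\ref{girth}), two of them are at distance exactly two; let $S$ be the
midpoint. If one of the others lay outside $N[S]$, then $T_x$ would contain a cycle of length
at most six. So all of them lie in $N[S]$, and they span a simplex of $\Sigma_S$.

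By Gromov's link condition, $C$ is CAT(0).

\medskip\noindent\emph{Step 4: the action.}
The group $G$ acts on $C$. The action is cocompact, since there are finitely many orbits of
sheets, and each sheet is locally finite and cocompact under its stabilizer. A vertex of
kind (i) or (iii) determines a finite nonempty set of vertices of $X$, so its stabilizer is
finite. Every cube of positive dimension contains such a vertex. As $G$ is torsion-free, the
only nontrivial cell stabilizers are the stabilizers of sheets. They are finitely generated
free groups, hence special, and they are quasiconvex. The theorem of Groves and Manning now
applies.
\end{proof}

\section{Virtual specialness: proof of Theorem \ref{special}}

\begin{proof}
Fix a splitting of $Y$ as in Lemma \ref{fans} with $M=130$. We shall partition the faces of
$Y$ into strongly connected subcomplexes, called \emph{blocks}. Such a partition defines a
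cone complex $\hat Y$, whose base is the 1-skeleton of $Y$ and which has a cone over the
1-skeleton of each block. We give $\hat Y$ a splitting by letting each block which is a
single face keep its classes, and putting every other block in the first class at each of
its edges.

Start with the partition into single faces. As long as the link of some base vertex of
$\hat Y$ contains a cycle with at most seven breaks, merge all the blocks on that cycle into
one. The number of blocks decreases, so the process stops. The final cone complex satisfies
the hypothesis of Theorem \ref{criterion}. If all blocks are simply connected, then
$\pi_1(\hat Y)=\pi_1(Y)$, because both groups are the quotient of the fundamental group of
the 1-skeleton by the loops lying in blocks. It remains to prove that the blocks are simply
connected.

Suppose that $K$ is a strongly connected union of $m$ blocks $K_1,\dots,K_m$, and that at
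least $s$ edges lie in more than one $K_i$. Then (\ref{rank}) gives
\begin{equation}\label{add}
r(K)\ge\sum_i r(K_i)+s-m+1.
\end{equation}
We can take $s=m$ for the blocks on a cycle in a link, and $s=m-1$ for the blocks on a
simple path. Let $\mu(K)$ be the total number of mergers used to make the block $K$, and
call $K$ \emph{large} if $\mu(K)\ge1$. By (\ref{add}) and induction, $r(K)\ge\mu(K)$.

We show by induction that {\it every large block $K$ has $\mu(K)\le3$ and is a union of at
most $10\mu(K)$ straight fans.} Consider the cycle used in a merger. Suppose it passes
through four or more large blocks, and take an arc of it which starts and ends at large
blocks and contains exactly four of them. The single faces on this arc form at most
$7+3=10$ straight fans. So the union of the blocks on the arc is a strongly connected union
of at most $130$ straight fans. It has $r\ge4$ by (\ref{add}), which contradicts Lemmas
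\ref{fans} and \ref{small}(a).

The cycle therefore passes through at most three large blocks, and its single faces form at
most $10$ straight fans. The new block $K$ has $\mu(K)\le10$ and is a union of at most
$10\mu(K)\le M$ straight fans. The same two lemmas give $\mu(K)\le r(K)\le3$. This completes
the induction.

A block with $\mu=0$ is a face, and a block with $\mu=1$ is a wheel. A block with $\mu\ge2$
has $r\ge2$ and $f\le v$, so it is simply connected by Lemma \ref{small}(a).
\end{proof}

\section{Immersions and the Euler characteristic}

In this section $p\le c/n$, where $c<c_2$ is fixed. We use the theorem of Linial and Peled
\cite[Theorem 1.1]{LP}: {\it a.a.s.\ $H_2(Y;\Q)$ is spanned by the tetrahedra contained in
$Y$.} The expected number of tetrahedra is bounded, and a.a.s.\ no two of them share a face.
Let $Y'$ be obtained by deleting one face from each tetrahedron. Then a.a.s.
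\begin{equation}\label{prime}
\pi_1(Y')=\pi_1(Y),\qquad H_2(Y';\Q)=0 .
\end{equation}
In particular every subcomplex of $Y'$ has $f\le e$. We need this inequality with a uniform
gain.

\begin{lemma}\label{slack}
There is $\epsilon=\epsilon(c)>0$ such that a.a.s.\ every pure subcomplex $Z\subset Y$
satisfies $f(Z)\le(1-\epsilon)e(Z)$.
\end{lemma}

\begin{proof}
Each link of $Y$ is a random graph $G(n-1,p)$ with $p\le3/n$. The expected number of
subgraphs with $k$ vertices and $m$ edges, in all the links together, is at most
\begin{equation}\label{count}
n\left(\frac{\ee n}k\right)^k\left(\frac{3\ee k^2}{2mn}\right)^m .
\end{equation}
For $m>k$ this is at most $n(5\ee)^k(5k/n)^{m-k}$. Let $\theta>0$ be a small constant. The
sum of this bound over $k\le\theta n$ is $O(1)$ for $m=\lfloor1.01k\rfloor+1$, and is $o(1)$
for $m=\lfloor1.01k\rfloor+2$. The sum of (\ref{count}) over all $k$, with $m=10k$, is also
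$o(1)$. A given set of at most $\beta n$ vertices of a link meets more than $\theta n/10$
edges with probability at most $(30\ee\beta/\theta)^{\theta n/10}$, which is below $4^{-n}$
for a small constant $\beta$. So for any constant $A$ the following hold with probability
$1-O(1/A)-o(1)$.
\begin{enumerate}
\item[(a)] In every link, a subgraph with $k\le\theta n$ vertices has at most $1.01k+1$
edges. In all but $A$ of the links, every such subgraph has at most $1.01k$ edges.
\item[(b)] In every link, a subgraph with $k$ vertices has at most $10k$ edges.
\item[(c)] In every link, a set of at most $\beta n$ vertices meets at most $\theta n/10$
edges.
\end{enumerate}
Our $\epsilon$ will not depend on $A$, so we may assume (a)--(c). Put
$\delta=\beta\theta/2$, and write $e=e(Z)$ and $f=f(Z)$.

\emph{Case 1: $f\le100A$.} By Lemmas \ref{fans} and \ref{small}(a), a.a.s.\ each strongly
connected component of $Z$ has $r\le3$. A component with $j$ faces thus has at least $2j-2$
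edges. It follows that it has at least $3j/2$ edges, this being clear for $j\le3$. The
components share no edges, so $f\le 2e/3$.

\emph{Case 2: $f>100A$ and $e\le\delta n^2$.} Let $B$ be the set of vertices whose degree
in $Z$ exceeds $\theta n$, and let $D$ be the sum of their degrees. Then
$\theta n|B|\le D\le2e$, so $|B|\le\beta n$. Let $f_i$ count the faces of $Z$ with exactly
$i$ vertices in $B$. Apply (a) at the vertices outside $B$, and (b) and (c) at the vertices
of $B$. This gives
$$3f_0+2f_1\le1.01(2e-D)+A,\qquad f_1\le10D,\qquad f_2+f_3\le D/10 .$$
Hence
$$2.05f\le(3f_0+2f_1)+0.05f_1+3(f_2+f_3)\le2.02e+A,$$
and so $2.04f\le2.02e$.

\emph{Case 3: $e>\delta n^2$.} We add a few random faces, as in \cite{LP}. A graph with at
most $\alpha n^3$ triangles contains the boundaries of $\delta n^2/2$ or more faces of $Y$
with probability at most $(6\ee\alpha/\delta)^{\delta n^2/2}$. This is below $2^{-n^2}$ for
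a small constant $\alpha>0$. So a.a.s.\ every $Z\subset Y$ with $f\ge\delta n^2/2$ has more
than $\alpha n^3$ triangles in its 1-skeleton. Also $Y$ has $O(n^2)$ faces, a.a.s.

Let $\kappa=(c_2-c)/2$ and $\epsilon=\min(\alpha\kappa/2,\,1/102)$. Obtain $Y^+$ from $Y$ by
adding each triangle independently with probability $\kappa/n$. Suppose that $Y$ has the
two properties just stated and contains $Z$ with $e>\delta n^2$ and $f>(1-\epsilon)e$. With
conditional probability $1-o(1)$, at least $\alpha\kappa n^2/2$ new faces have their
boundaries in $Z$. Since $e\le n^2/2$, we then have
$$\dim H_2(Y^+;\Q)\ge\alpha\kappa n^2/2-\epsilon e\ge\alpha\kappa n^2/4 .$$
But $Y^+$ is a random 2-complex with parameter at most $(c+\kappa)/n$, and $c+\kappa<c_2$.
By the theorem of Linial and Peled this event has probability $o(1)$. So a.a.s.\ there is no
such $Z$.
\end{proof}

We call a simplicial map an \emph{immersion} if it is injective on the closed star of every
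vertex. This differs from the use of the word in \cite{CFK}: an immersed complex may cover
a face of $Y$ many times, and its size is not bounded in terms of $n$.

\begin{theorem}\label{npi}
A.a.s.\ every finite nonempty closed complex $W$ which admits an immersion into $Y'$ has
$\chi(W)<0$.
\end{theorem}

\begin{proof}
Take $\epsilon$ from Lemma \ref{slack} and fix an integer $L>14/\epsilon$. We assume
(\ref{prime}), the conclusion of Lemma \ref{slack}, and the conclusion of Lemma \ref{fans}
with $M=4L^2$. We may also assume that all links of $W$ are connected, since splitting a
vertex with disconnected link increases $\chi$ and leaves an immersed closed complex.

For $t\ge1$, let $Z_t$ consist of the faces of $Y'$ with at least $t$ preimages. Different
preimages of a face share no edge, so every edge of $Z_t$ has at least $t$ preimages.
Therefore
\begin{equation}\label{faces}
f(W)=\sum_tf(Z_t)\le(1-\epsilon)\sum_te(Z_t)\le(1-\epsilon)e(W).
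\end{equation}

Call a vertex of $W$ \emph{small} if its degree is less than $L$. Since $W$ is closed, every
link contains a cycle, so every vertex is the centre of a wheel. We claim that {\it for any
vertex $y$, a tree in $\Lk(y)$ with at most $L$ vertices contains at most two small
neighbours of $y$.} Otherwise the faces of the tree and the stars of three small neighbours
form a strongly connected complex with at most $4L^2$ faces. Its image in $Y'$ is strongly
connected, has $f\le v$ and $H_2=0$, and contains wheels with three distinct centres. This
contradicts Lemma \ref{small}(b).

Every vertex has at least three neighbours. Applying the claim to a spanning tree of the
link, we see that every small vertex has a neighbour which is not small. Now let $y$ have
degree $m\ge L$. Cut a walk around a spanning tree of $\Lk(y)$ into at most
$\lceil2m/L\rceil\le3m/L$ segments with at most $L$ vertices each. By the claim, $y$ has at
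most $6m/L$ small neighbours. Summing over the vertices which are not small gives
$$v(W)\le\sum_{\deg y\ge L}\left(1+\frac{6\deg y}L\right)\le\frac{14}{L}\,e(W)
<\epsilon\, e(W).$$
Together with (\ref{faces}) this shows that $\chi(W)<0$.
\end{proof}

The next deduction is due to Wise \cite{W1}. We include the short argument.

\begin{corollary}\label{li}
The group $\pi_1(Y)$ is locally indicable, a.a.s.
\end{corollary}

\begin{proof}
Let $H\subset\pi_1(Y')$ be a finitely generated subgroup which does not map onto $\Z$.
Finitely many of its relations already force its abelianization to be finite. By simplicial
approximation, there are a finite connected complex $W$ of dimension at most two with
$H_1(W;\Q)=0$ and a simplicial map $W\to Y'$ which carries $\pi_1(W)$ onto $H$. Choose $W$
with the fewest vertices.

Suppose that two distinct vertices at distance at most two have the same image, and identify
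them. The short path between them becomes null-homotopic, so $\pi_1(W)$ maps onto the
fundamental group of the quotient simplicial complex. This contradicts minimality. Hence
$W\to Y'$ is an immersion.

Collapse faces of $W$ through free edges for as long as possible. If faces remain, they form
a closed complex $W'$. The collapsed complex is obtained from $W'$ by adding vertices and
edges, so $H_1(W';\Q)=0$ and $\chi(W')\ge1$. This contradicts Theorem \ref{npi}. Thus $W$
collapses to a graph, which must be a tree, and $H$ is trivial.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of (A)]
Let $G=\pi_1(Y)=\pi_1(Y')$. By Corollary \ref{li} and Theorem \ref{special}, a.a.s.\ $G$ is
locally indicable, hyperbolic and virtually special. We use two further results.

The first is due to Jaikin-Zapirain and L\'opez-\'Alvarez \cite[\S8]{JL}: {\it if $G$ is
locally indicable, then the von Neumann rank of a matrix over $\Z[G]$ is at least the rank
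of the integer matrix obtained by sending every element of $G$ to $1$.} Apply this to the
boundary map $\partial_2$ of the universal cover of $Y'$. The corresponding integer matrix
is the boundary map of $Y'$, which has rank $f(Y')$ by (\ref{prime}). So $\partial_2$ is
injective on $\ell^2$-chains, and in particular on finite chains. The universal cover is
therefore contractible. It follows that $G$ has cohomological dimension at most two and that
its second $\ell^2$-Betti number vanishes.

The second is due to Kielak and Linton \cite[Theorem 1.1]{KL}: {\it a hyperbolic, virtually
special group of rational cohomological dimension at most two, whose second $\ell^2$-Betti
number vanishes, is virtually free-by-cyclic.} All of these hypotheses hold for $G$.
\end{proof}

\begin{proof}[Proof of (B)]
We combine the two results which Newman \cite{N} used to rule out freeness. Aronshtam and
Linial \cite{AL1} prove that $H_2(Y)\ne0$ for $p=c/n$, $c>c_2$, by performing a bounded
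number of rounds of collapses and counting what remains. Their count shows that {\it for
some $\delta>0$, a.a.s.\ $Y$ contains a pure subcomplex with $f-e\ge\delta n^2$.} This
property persists for larger $p$. Costa and Farber \cite{CF} proved that {\it for
$p\ll n^{-46/47}$, a.a.s.\ the tetrahedra in $Y$ share no faces, and deleting one face from
each of them leaves an aspherical complex $Y'$.} The number of deleted faces is a.a.s.\
$o(n^2)$. So $Y'$ is an aspherical complex with fundamental group $\pi_1(Y)$, and it contains
a subcomplex $Z$ with $f(Z)>e(Z)$.

Suppose that a subgroup $G_1\subset\pi_1(Y)$ of finite index $k$ has a free normal subgroup
$N$ with cyclic quotient. Replacing $G_1$ by $N$ if the quotient is finite, we may assume that
the quotient is trivial or infinite cyclic. Then $R=\Q[G_1/N]$ is a commutative domain. Let
$Y_N$ be the covering of $Y'$ with group $N$. The 2-chains and 1-chains of the preimage of
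$Z$ in $Y_N$ are free $R$-modules of ranks $kf(Z)>ke(Z)$. So the boundary map between them
has a nonzero kernel, and $H_2(Y_N;\Q)\ne0$. This is impossible, since $Y_N$ is aspherical and
has free fundamental group.
\end{proof}

\section{Remarks concerning the range $c>c_2$}

\begin{remark}
The constant $2.82$ enters only through inequality (\ref{sub}), which says that straight
fans form a subcritical branching process. We do not expect it to be the threshold for
virtual specialness, and we have not determined that threshold. What Theorem \ref{main}
requires is that (\ref{sub}) still holds at $c_2$.
\end{remark}

\begin{remark}
For $p=c/n$ with $c_2<c\le2.82$, the group $\pi_1(Y)$ is a.a.s.\ virtually special and of
cohomological dimension two, but not virtually free-by-cyclic. According to a recent preprint
of Fisher, Linton and S\'anchez-Peralta \cite{FLS}, such a group cannot be coherent. Granting
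that result, which is not used above, coherence is also lost exactly at $c_2$. Our arguments
do not decide whether local indicability is lost there as well.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol,
D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{AL1} L. Aronshtam, N. Linial, \emph{When does the top homology of a random
simplicial complex vanish?}, Random Structures Algorithms 46 (2015).

\bibitem{AL2} L. Aronshtam, N. Linial, \emph{The threshold for $d$-collapsibility in random
complexes}, Random Structures Algorithms 48 (2016).

\bibitem{ALLM} L. Aronshtam, N. Linial, T. \L uczak, R. Meshulam, \emph{Collapsibility and
vanishing of top homology in random simplicial complexes}, Discrete Comput. Geom. 49 (2013).

\bibitem{As} C. Ashcroft, \emph{Link conditions for the Haagerup property}, preprint.

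\bibitem{BHK} E. Babson, C. Hoffman, M. Kahle, \emph{The fundamental group of random
2-complexes}, J. Amer. Math. Soc. 24 (2011).

\bibitem{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature},
Springer, 1999.

\bibitem{CF} A. Costa, M. Farber, \emph{The asphericity of random 2-dimensional complexes},
Random Structures Algorithms 46 (2015).

\bibitem{CFK} A. Costa, M. Farber, T. Kappeler, \emph{Topology of random 2-complexes},
arXiv:1006.4229.

\bibitem{FH} M. Feighn, M. Handel, \emph{Mapping tori of free group automorphisms are
coherent}, Ann. of Math. 149 (1999).

\bibitem{FLS} S. Fisher, M. Linton, P. S\'anchez-Peralta, \emph{Coherent RFRS groups},
preprint.

\bibitem{GM} D. Groves, J. Manning, \emph{Hyperbolic groups acting improperly}, Geom.
Topol. 27 (2023).

\bibitem{HW} F. Haglund, D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17
(2008).

\bibitem{HKP} C. Hoffman, M. Kahle, E. Paquette, \emph{Spectral gaps of random graphs and
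applications}, Int. Math. Res. Not. (2021).

\bibitem{JL} A. Jaikin-Zapirain, D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck
approximation conjectures for one-relator groups}, Math. Ann. 376 (2020).

\bibitem{KKW} D. Kielak, R. Kropholler, G. Wilkes, \emph{$\ell^2$-Betti numbers and
coherence of random groups}, J. Lond. Math. Soc. 106 (2022).

\bibitem{KL} D. Kielak, M. Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct.
Anal. 34 (2024).

\bibitem{LM} N. Linial, R. Meshulam, \emph{Homological connectivity of random 2-complexes},
Combinatorica 26 (2006).

\bibitem{LP} N. Linial, Y. Peled, \emph{On the phase transition in random simplicial
complexes}, Ann. of Math. 184 (2016).

\bibitem{LW} L. Louder, H. Wilton, \emph{Uniform negative immersions and the coherence of
one-relator groups}, Invent. Math. 236 (2024).

\bibitem{N} A. Newman, \emph{Freeness of the random fundamental group}, J. Topol. Anal. 12
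(2020).

\bibitem{OW} Y. Ollivier, D. Wise, \emph{Cubulating random groups at density less than
$1/6$}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem{W1} D. Wise, \emph{Coherence, local indicability and nonpositive immersions},
J. Inst. Math. Jussieu 21 (2022).

\bibitem{W2} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of
Mathematics Studies 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
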